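# GCH does not imply the existence of an ℵ₂-Souslin tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Relative to an ω-Erdős cardinal, we prove that GCH is consistent with the nonexistence of ℵ₂-Souslin trees. The proof applies to the successor of any regular uncountable λ. After a collapse, we destroy all λ⁺-Souslin trees by an iteration that adds no λ-sequences. We also prove that such a model cannot be obtained by a κ-cc forcing that turns an inaccessible κ into λ⁺.

## 1. Introduction

Jensen proved that GCH is consistent with the nonexistence of ℵ₁-Souslin trees [3]. The corresponding problem for ℵ₂ dates from the 1970s [8]. The main previous results are these.

- Jensen [6] constructed an ℵ₂-Souslin tree from CH and $\diamondsuit(E^{\omega_2}_{\omega_1})$. Gregory [5] constructed one from GCH and a nonreflecting stationary subset of $E^{\omega_2}_\omega$.
- Rinot [10] constructed one from GCH and $\square(\omega_2)$. So a model of GCH without such trees requires at least a weakly compact cardinal.
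- Laver and Shelah [9] obtained, from a weakly compact cardinal, a model of CH without ℵ₂-Souslin trees. In their model $2^{\aleph_1}>\aleph_2$.
- Rinot, Yadai and You [11] constructed *full* ℵ₂-Souslin trees from square and diamond principles. They also showed that GCH is consistent with the nonexistence of full ones.

A preprint of Asperó and Golshani [2] announced a model of GCH in which all ℵ₂-Aronszajn trees are special, although the problem was subsequently still listed as open [4]. We return to that announcement after Theorem B.

**Theorem A.** *Let $V$ be a countable transitive model of ZFC + GCH, and let $j:V\to V$ be an (external) elementary embedding with critical point $\kappa$. Let $\lambda<\kappa$ be regular and uncountable in $V$. Then $V$ has a ${<}\lambda$-closed forcing extension in which GCH holds, $\kappa=\lambda^+$, and there are no $\lambda^+$-Souslin trees.*

Such $V$ and $j$ exist if there is an ω-Erdős cardinal η, and in particular if there is a measurable cardinal. Take an ω-sequence of indiscernibles for $L_\eta$, collapse its Skolem hull, and let $j$ shift the indiscernibles.

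**Corollary.** *If ZFC with an ω-Erdős cardinal is consistent, then so is ZFC + GCH + "there are no ℵ₂-Souslin trees".*

Our iteration adds dominating functions on κ. The second theorem shows that new clubs cannot be avoided.

**Theorem B.** *Let $\lambda=\lambda^{<\lambda}$ be uncountable and let $\kappa=\lambda^+=2^\lambda$. Suppose the club filter on $\kappa$ has a base $\mathcal D$ such that $|\{C\cap\gamma:C\in\mathcal D\}|\le\lambda$ for all $\gamma<\kappa$. Then there is a $\kappa$-Souslin tree.*

In a κ-cc extension of a model where κ is inaccessible, the ground-model clubs form such a base. The forcing in [2] is asserted to be κ-cc, where κ is the weakly compact cardinal that becomes ℵ₂. By Theorem B, no forcing has all the properties asserted there.

We do not settle whether a weakly compact cardinal suffices for Theorem A, or whether GCH is consistent with all ℵ₂-Aronszajn trees being special.

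**Method.** We kill a tree by adding a sparse set that meets every branch of cofinality λ boundedly. The difficulty is to show that the iteration adds no λ-sequences. A master condition for $j$ must avoid the branches given by level κ of the image trees. Section 4 shows that generic filters can be built while avoiding these branches. The branches themselves depend on earlier coordinates of the master condition, and Sections 5 and 6 bound the possibilities for them in advance.

Several ingredients have antecedents:

- Jensen's generic clubs [3], and Shelah's promises and towers of models [13, Ch. V];
- the forcing of Abraham and Todorčević [1];
- the use of a large cardinal to split branches [9];
- the use of $\diamondsuit(\lambda)$ to guess an initial part of a construction [12].

The ω-step argument for Theorem B is modelled on Shelah's club-guessing proofs.

**Conventions.** *Small* means of size less than λ, and *closed* means ${<}\lambda$-closed. For λ = ω₁, read "countable" and "σ-closed". Stronger conditions are smaller. A *λ-model* is an elementary submodel of some large $\mathcal H(\chi)$ that has size λ, includes λ+1, and is closed under small sequences.

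We use three standard facts (for the first two, see [7, §7]).

- (Kurepa) A tree of height λ⁺ with small levels has a cofinal branch.
- (Specker) If $\lambda^{<\lambda}=\lambda$, there is a λ⁺-Aronszajn tree.
- Adding a Cohen subset of λ adds a $\diamondsuit(\lambda)$-sequence, and closed forcing preserves such sequences.

## 2. The collapse

Fix $V,j,\kappa,\lambda$ as in Theorem A. As usual, κ is Mahlo in $V$ and $j$ fixes $V_\kappa$ pointwise. Let $*$ be the ordinal 1, which is not a forcing name.

In $V$, for Mahlo $\theta>\lambda$, define $\mathbb C(\theta)$ as follows. Its coordinates are the pairs $(\varepsilon,\zeta)$ with ε inaccessible and $\lambda<\varepsilon\le\zeta<\theta$. A condition $c$ assigns to each coordinate a sequence $c(\varepsilon,\zeta)\in{}^{<\lambda}V_\zeta$, so that:

- only a small set of ε have some $c(\varepsilon,\zeta)$ nonempty;
- for each ε, fewer than ε of the sequences $c(\varepsilon,\zeta)$ are nonempty;
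- only a small set of coordinates carry a sequence in which $*$ occurs.

The order is coordinatewise end-extension. We identify a condition with its nonempty part, and write $c\restriction\alpha$ for the part with $\zeta<\alpha$.

This forcing is closed, with coordinatewise unions as infima, and it factors as a product at every α. It is θ-cc. Indeed, given conditions $c_\alpha$ for $\alpha<\theta$, we have $c_\alpha\restriction\alpha\in V_\alpha$ for inaccessible $\alpha>\lambda$. Fodor's lemma gives $\alpha<\beta$ with $c_\alpha\restriction\alpha=c_\beta\restriction\beta$ and $c_\alpha\in V_\beta$, and these two conditions are compatible. Each coordinate adds a surjection $g_{\varepsilon,\zeta}:\lambda\to V_\zeta$.

Let $G^*$ be generic for $\mathbb C(j(\kappa))$, and put
$$\mathbb C=\mathbb C(\kappa),\qquad G=G^*\cap\mathbb C,\qquad W=V[G],\qquad W^*=V[G^*],\qquad W_\zeta=V[G^*\restriction\zeta].$$
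Then $W$ satisfies GCH, $\kappa=\lambda^+$ and $\diamondsuit(\lambda)$. The model $W^*$ is an extension of $W$ by the closed forcing $\mathbb B$ consisting of the conditions on coordinates with $\zeta\ge\kappa$.

The embedding lifts to $j:W\to W^*$. If $M\in W$ has size κ there, then $j\restriction M\in W^*$, since $j(f(\alpha))=j(f)(\alpha)$ for a surjection $f:\kappa\to M$ in $W$.

## 3. The iteration

A *node* is a pair $(\alpha,k)\in\kappa\times\lambda$, and its height is α. All our κ-trees have underlying set $\kappa\times\lambda$, with these heights. This loses nothing, since a disjoint union of λ copies of a κ-Souslin tree is κ-Souslin.

For a set $b$ of nodes, $b\restriction\alpha$ and $b\restriction[\alpha,\beta)$ denote restrictions by height, and $\sigma(b)$ is the least α with $b=b\restriction\alpha$. When a tree is understood, $y{\downarrow}$ is the downward closure of $y$.

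Let $E=\{\delta<\kappa:\operatorname{cf}^W(\delta)=\lambda\}$. Fix in $W$:

- a continuous increasing cofinal sequence $\langle\delta_i:i<\lambda\rangle$ in each $\delta\in E$;
- an enumeration $\langle\vec y^{\,\gamma}:\gamma<\kappa\rangle$ of all sequences $\vec y^{\,\gamma}=\langle y^\gamma_i:i<\lambda\rangle$ of small sets of nodes.

Work in an extension of $W$ with the same λ-sequences, and let $U$ be a κ-tree.

**Definition 3.1.** A condition in $Q(U)$ is a pair $(a,h)$. The *stem* $a$ is a bounded set of nodes with at most one node of each height. The *promise* $h$ is a function from κ to κ. Put $(b,k)\le(a,h)$ if $b\restriction\sigma(a)=a$, $k\ge h$ pointwise, and:

1. if $b\setminus a$ has a node of height α, then $\alpha\ge h(\sigma(b\restriction\alpha))$;
2. if $\delta\in E$, $\delta>\sigma(a)$ and $\gamma<h(\delta)$, then $b\restriction[\delta_i,\delta)$ is disjoint from $y^\gamma_i{\downarrow}$ for club many $i<\lambda$.

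Write $(b,k)\le_B(a,h)$ if in addition $(b\setminus a)\cap B=\emptyset$.

Clause 2 is automatic at δ when $b\restriction\delta$ is bounded below δ.

**Lemma 3.2.**

(a) *$Q(U)$ is a partial order with top element $(\emptyset,0)$. A small descending sequence of conditions $(a_i,h_i)$ has infimum $(\bigcup_i a_i,\sup_i h_i)$. Conditions with the same stem are compatible.*

(b) *Let $\langle(a_i,h_i):i<\lambda\rangle$ be descending and continuous, and put $a=\bigcup_i a_i$ and $h=\sup_i h_i$. Suppose that for each $\gamma<h(\sigma(a))$, the set $a\setminus a_i$ misses $y^\gamma_i{\downarrow}$ for all large $i$. Then $(a,h)$ is a lower bound.*

(c) *The union $A$ of the stems in a generic filter is unbounded. A condition $(a,h)$ is in the filter iff $(A\restriction\beta,h)\le(a,h)$ for all large $\beta$. For every promise $h$, the filter contains $(A\restriction\beta,h)$ for all large $\beta$.*

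(d) *If $\kappa$ is preserved, then $U$ has an antichain of size $\kappa$ in the extension.*

*Proof.* Part (a) follows from the definition. For infima, note that a small union of stems is unbounded below $\delta\in E$ only if one of the stems is.

For (b), only clause 2 at $\delta=\sigma(a)$ needs checking, and only when the stems do not stabilize. In that case $\sigma(a_i)=\delta_i$ for club many $i$, and the hypothesis gives the clause.

For (c), one can always increase the promise or add one sufficiently high node. Members of the filter clearly satisfy the stated criterion. A condition satisfying the criterion is compatible with every member of the filter, and so belongs to it.

For (d), take $(a,h)$ in the filter such that $\langle\{\delta\}\times i:i<\lambda\rangle$ has index below $h(\delta)$ for every $\delta\in E$. Suppose some node $v$ has λ predecessors in $A\setminus a$. Let δ be the supremum of the heights of the first λ of them. The node $u\le_U v$ of height δ lies in $\{\delta\}\times i$ for all large $i$, contradicting clause 2. So $A\setminus a$ is a tree of height at most λ and size κ. One of its levels has size κ. ∎

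We call $A$ the *generic set*. By (c), it determines the generic filter. If $(a,h)$ is in the filter and $b\supseteq a$ is a proper initial segment of $A$, then $(b,h)$ is in the filter and extends $(a,h)$.

In $W$, define an iteration $\langle P_\nu:\nu\le\kappa^+\rangle$ with supports of size at most λ. Its iterands are $\dot Q_\mu=Q(\dot U_\mu)$, where $\dot U_\mu$ is forced to be a κ-Aronszajn tree. Coordinates of conditions are names in $\mathcal H(\kappa^+)$ forced to belong to the iterand.

To choose the trees, list each element of $\mathcal H(\kappa^+)$ cofinally often in type κ⁺. At stage μ, use the listed object if it is a $P_\xi$-name for some $\xi\le\mu$ and its value is currently a κ-Aronszajn tree. Otherwise use any κ-Aronszajn tree.

For $\mu<\kappa^+$, call $P_\mu$ *sound* if it adds no λ-sequences and the conditions whose stems are all check names are dense. There are only κ sequences of such stems, so a sound $P_\mu$ is κ⁺-cc. The definition of $P_\nu$ makes sense when all earlier stages are sound, and $P_\nu$ is then closed. We shall prove that every stage is sound.

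For a generic $H\subseteq P_\nu$, write $H_\mu$ for its restriction to $P_\mu$, $H^\mu$ for its filter on $Q_\mu$, and $A^\mu$ for the corresponding generic set.

Given $p\in P_\nu$, densely many $p'$ either extend $p$ or satisfy $p'\restriction\mu\Vdash p'(\mu)\perp p(\mu)$ for some μ. Indeed, if no extension of a condition satisfies the second alternative, choose a name for a common extension with $p$ at each coordinate. Consequently,
$$p\in H\iff p(\mu)[H_\mu]\in H^\mu\text{ for all }\mu<\nu.\tag{3.1}$$

**Throughout Sections 4 and 5, $\nu<\kappa^+$ and $P_\mu$ is sound for all $\mu<\nu$.**

## 4. Generic filters that avoid branches

A set $B$ of nodes is *thin* in $U$ if for each $\delta<\kappa$ there is a small $y$ with $B\restriction\delta=(y{\downarrow})\restriction\delta$. Thin sets are downward closed and have small levels. A small union of thin sets is thin.

Fix the following *data* in $W$.

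- An increasing sequence $\langle\kappa_\mu:\mu<\nu\rangle\in V$ of ordinals in $[\kappa^+,j(\kappa))$. Let $\mathbb B_\mu$ be the part of $\mathbb B$ with $\zeta<\kappa_\mu$, and let $\mathbb B_\nu=\mathbb B$.
- A condition $p^0\in P_\nu$ and a small set $I\subseteq\nu$.
- For $\mu<\nu$ and $i<\lambda$, a $\mathbb B_\mu$-name $\dot{\mathcal C}^\mu_i$ for a small family of sets of nodes.

In a $\mathbb B$-extension we define filters $K^\mu$ by recursion. Put
$$K_\mu=\{p\in P_\mu: p(\xi)[K_\xi]\in K^\xi\text{ for all }\xi<\mu\},$$
and suppose $K_\mu$ is $W$-generic. Let $B^\mu_i$ be the union of those members of $\mathcal C^\mu_i$ that are thin in $\dot U_\mu[K_\mu]$. Let $g=g_{\kappa,\kappa_\mu}$.

The *play at μ* is a descending sequence of *positions* $q_i\in\dot Q_\mu[K_\mu]$, for $i<\lambda$. It starts with $q_0=p^0(\mu)[K_\mu]$ and takes infima at limits. Its successor steps are as follows.

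- Stage $i$ *proposes* $q$ if $g(i)$ is a $\mathbb C$-name for a $P_\mu$-name whose value under $G$ and $K_\mu$ is a condition $q\le q_i$.
- This proposal is *vetoed* if $q\not\le_{B^\mu_i}q_i$, and either $\mu\in I$ or $*$ occurs in $g\restriction i$.
- If there is a proposal $q$ and it is not vetoed, put $q_{i+1}=q$. Otherwise put $q_{i+1}=q_i$.

Let $K^\mu$ be the filter generated by the positions.

**Theorem 4.1.** *For all data, $\mathbb B$ forces that $K_\nu$ is a $W$-generic filter on $P_\nu$.*

The proof occupies this section. By induction, assume that $\dot K_\mu$ is a $\mathbb B_\mu$-name for a generic filter whenever $\mu<\nu$. It suffices to show that $K_\nu$ meets every dense set. It is upward closed, and the dense sets used for (3.1) then show that it is directed.

### 4.1. Settled and consistent conditions

Let $\xi<\mu\le\nu$ and $r\in\mathbb B_\mu$. Write $r|\xi$ for the restriction of $r$ to $\mathbb B_\xi$. Write $r(\xi)$ for $r(\kappa,\kappa_\xi)$, and $l^r_\xi$ for its length. Call ξ *active in $r$* if $\xi\in I$ or $*$ occurs in $r(\xi)$. The set of active coordinates is small.

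Call $r$ *settled* if, for each active ξ, the condition $r|\xi$ decides which stages below $l^r_\xi$ are vetoed when the entries are $r(\xi)$. At an inactive coordinate, none of these stages is vetoed. Settled conditions are closed under small descending infima. They are dense: make the required decisions, and repeat ω times.

Once the vetoed stages are known, position number $l^r_\xi$ can be computed from $r(\xi)$ and the $P_\xi$-generic filter. For settled $r$, let $p_r(\xi)$ be a canonical name for the result of this computation. Fewer than κ of the sequences $r(\xi)$ are nonempty, so $p_r\in P_\mu$. We have $r\Vdash p_r\in\dot K_\mu$. The map $r\mapsto p_r$ preserves order and small descending infima, coordinate by coordinate.

Let $H_\mu$ be any $W$-generic filter on $P_\mu$. Call $r\in\mathbb B_\mu$ *consistent* with $H_\mu$ if for every $p\in H_\mu$, some extension of $r$ forces $p\in\dot K_\mu$. For $\mu<\nu$ and consistent $r$, the usual facts about quotients hold.

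**(Q1)** If $r$ forces that $W[\dot K_\mu]$ satisfies a statement about $\dot K_\mu$ with parameters in $W$, then $W[H_\mu]$ satisfies it about $H_\mu$.

**(Q2)** $r$ has a consistent extension in each dense $D\subseteq\mathbb B_\mu$ from $W$.

For (Q1), no $p\in H_\mu$ can force the negation. For (Q2), suppose $p\in H_\mu$ forces that there is no such extension. Take $s\le r$ in $D$ forcing $p\in\dot K_\mu$. A generic filter through $s$ yields a generic $K_\mu\ni p$ with which $s$ is consistent, a contradiction.

### 4.2. Good conditions

Fix a settled $r^0\in\mathbb B$. In $W$, take $X\prec\mathcal H(\chi)$ of size κ, closed under λ-sequences and containing all objects of $W$ fixed so far. Enumerate $X$ in type κ, and let $X_\beta$ consist of its first β elements. The word *first* will refer to this enumeration.

For $\mu<\nu$, the κ⁺-cc gives $X[H_\mu]\cap W=X$. So by elementarity of $X[H_\mu]$, the extension in (Q2) can be found in $X$ when $r,D\in X$.

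For $\delta\in E$, let $Y_\delta\subseteq X$ be the set of infima of small directed subsets of $X_\delta\cap\mathbb B$. It has size at most λ. Using $\diamondsuit(\lambda)$, fix conditions $\rho^\delta_i\in X\cap\mathbb B$, for $i<\lambda$, with this property in every closed extension of $W$:

**(◇)** For every continuous descending sequence $\langle t_i:i<\lambda\rangle$ in $Y_\delta$, there are stationarily many $i$ with $t_i=\rho^\delta_i$.

By recursion on $\xi<\nu$, choose a $P_\xi$-name for an increasing sequence $\langle N^\xi_\beta:\beta<\kappa\rangle$ of λ-models of $W[H_\xi]$, formed with a larger χ, and put
$$h_\xi(\beta)=N^\xi_\beta\cap\kappa.$$
We require $N^\xi_\beta$ to contain $\beta$, $\xi$, $H_\xi$, $\langle h_\eta:\eta<\xi\rangle$ and $\mathcal H(\chi)^W$. It must also contain everything fixed so far in $W$, including $r^0$, the enumeration of $X$, and the system of guesses $\rho^\delta_i$. Thus
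$$N^\xi_\beta\cap X=X_{h_\xi(\beta)}.$$

Now work in $W[H_\mu]$, where $\mu\le\nu$. For settled $r\in\mathbb B_\mu$, let $a^r_\xi$ be the stem of $p_r(\xi)[H_\xi]$, and let $\sigma^r_\xi=\sigma(a^r_\xi)$.

Call $r\in X\cap\mathbb B_\mu$ **μ-good** if it is settled, $p_r\in H_\mu$, and each active $\xi<\mu$ satisfies
$$(a^r_\xi,h_\xi)\in H^\xi\qquad\text{and}\qquad r|\xi\in X_{h_\xi(\sigma^r_\xi)}.\tag{G}$$

Restrictions of good conditions are good. Good conditions are closed under small descending infima, by (3.1) and the closure of the models $N^\xi_\beta$. The set of ξ-good conditions belongs to every $N^\xi_\beta$.

**Lemma 4.2.** *Let $\mu\le\nu$, and let $r$ be $\mu$-good.*

1. *For each active $\xi$ and each $\beta<\kappa$, there is a $\mu$-good $r'\le r$ with $\sigma^{r'}_\xi>\beta$.*
2. *$r$ is consistent with $H_\mu$.*
3. *If $\mu<\nu$, then $r$ has a $\mu$-good extension in every dense open $D\subseteq\mathbb B_\mu$ that belongs to $X$.*

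The lemma implies Theorem 4.1. Strengthen $p_{r^0}$ so that its promise dominates $h_\xi$ at each active ξ, and take a generic $H$ containing the result. Then $r^0$ is ν-good. Given a dense subset of $P_\nu$, choose $p\in H$ in it. By part 2, some extension of $r^0$ forces $p\in\dot K_\nu$. Since $r^0$ was an arbitrary settled condition, the theorem follows.

We prove the lemma by induction on μ. Assume all three parts hold below μ.

### 4.3. Sweeps

A *sweep* of a μ-good $r$ runs through the coordinates ξ active in $r$, in increasing order. At ξ, let $t_\xi$ be the infimum of $r|\xi$ and the conditions $s_\eta^+$ produced at earlier steps. Choose a ξ-good $s_\xi\le t_\xi$ and a proper initial segment $b_\xi$ of $A^\xi$.

Then let $s_\xi^+$ consist of $s_\xi$ together with the sequence $r(\xi)$ lengthened by one entry. That entry is the first name in $\mathcal H(\kappa^+)^V$ for the following condition:

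> $(b_\xi,h)$, if $p_r(\xi)$ has the form $(a^r_\xi,h)$; and $p_r(\xi)$ otherwise.

Here $a^r_\xi$ and $b_\xi$ are treated as fixed elements of $W$. Put $i=l^r_\xi$. The step *succeeds* if
$$a^r_\xi\subseteq b_\xi,\qquad s_\xi\Vdash(b_\xi\setminus a^r_\xi)\cap\dot B^\xi_i=\emptyset,\qquad s_\xi\in N^\xi_{\sigma(b_\xi)}.\tag{S}$$
The sweep stops if a step fails. If all steps succeed, its *result* is $t_\mu$, defined in the same way as $t_\xi$.

*If all steps before ξ succeed, then $t_\xi$ is ξ-good.* This includes the case ξ = μ. By (3.1), goodness can be checked separately at each $\eta<\xi$.

- Suppose a step took place at some $\eta'$ with $\eta<\eta'<\xi$. Then $t_\xi|\eta'$ is a small descending infimum of $\eta'$-good conditions.
- Suppose η was the last step. By (S), the new stage is forced not to be vetoed. The position computed with $H_\eta$ is $(b_\eta,h)\in H^\eta$, and (G) holds.
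- Otherwise η is inactive, and its sequence is unchanged.

We use two canonical kinds of sweep. In both, $t_\xi$ is the result of the same kind of sweep applied to $r|\xi$, so it is computed in $W[H_\xi]$.

Note that $B^\xi_i\restriction\alpha$ is forced to belong to $W$ for each $\alpha<\kappa$, since $P_\xi$ is sound. By part 3, every ξ-good condition has a ξ-good extension deciding it. By part 2 and (Q1), the decided value has the form $(y{\downarrow})\restriction\alpha$ in $\dot U_\xi[H_\xi]$, for a small $y$.

**The short sweep.** Let $v$ be the lowest node of $A^\xi\setminus a^r_\xi$. Put $b_\xi=a^r_\xi\cup\{v\}$, and let $s_\xi$ be the first ξ-good extension of $t_\xi$ forcing $v\notin\dot B^\xi_i$.

To see that $s_\xi$ exists, consider in $W[H_\xi]$ the set
$$\Gamma=\{w:\text{no }\xi\text{-good extension of }t_\xi\text{ forces }w\notin\dot B^\xi_i\}.$$
Deciding $\dot B^\xi_i\restriction(\alpha+1)$ shows that level α of Γ is small. Also, Γ is downward closed. For if a good extension excludes $w$, and $w'$ lies above $w$, then a further good extension deciding a long enough initial part of $\dot B^\xi_i$ excludes $w'$. Since $\dot U_\xi[H_\xi]$ is Aronszajn, Kurepa's theorem shows that Γ is bounded.

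By (G), the model $N^\xi_{\sigma^r_\xi}$ contains $r|\xi$, hence $t_\xi$, hence Γ. So all nodes of Γ have height below $h_\xi(\sigma^r_\xi)$. But $v$ has height at least $h_\xi(\sigma^r_\xi)$, by (G) and clause 1 of Definition 3.1. Thus $v\notin\Gamma$, and $s_\xi$ exists. It is definable from $t_\xi$, $i$ and $v$, so it belongs to $N^\xi_{\sigma(b_\xi)}$.

Hence *the short sweep always succeeds, and at each active ξ it raises the height of the stem above $h_\xi(\sigma^r_\xi)$.*

**The long sweep to $\delta\in E$.** Put $b_\xi=A^\xi\restriction\delta$, and let $s_\xi$ be the first ξ-good extension of $t_\xi$ deciding $\dot B^\xi_i\restriction\delta$. This sweep may fail.

For $i<\lambda$, define a small set $z^{\xi,\delta}_i$ in $W[H_\xi]$ as follows. Suppose $\rho^\delta_i|\xi$ is ξ-good and its long sweep to δ succeeds. Take the first ξ-good extension of the result that decides $\dot B^\xi_i\restriction\delta$. Let $z^{\xi,\delta}_i$ be the first small $y$ such that the decided value is $(y{\downarrow})\restriction\delta$. In all other cases put $z^{\xi,\delta}_i=\emptyset$.

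The sequence of these sets belongs to $N^\xi_\delta$, and it belongs to $W$ by soundness. Therefore
$$\langle z^{\xi,\delta}_i:i<\lambda\rangle=\vec y^{\,\gamma}\quad\text{for some }\gamma<h_\xi(\delta).\tag{4.1}$$

### 4.4. Proof of Lemma 4.2

**Part 1.** Suppose it fails. Choose a μ-good $r$ and an active $\xi_0$ for which
$$\delta=\sup\{\sigma^{r'}_{\xi_0}:r'\le r\text{ is }\mu\text{-good}\}$$
is least possible. Then $\delta<\kappa$. In this part, *extension* means μ-good extension of $r$.

We claim that for every extension $r'$ and every ξ active in $r'$,
$$h_\xi(\sigma^{r'}_\xi)<\delta,\qquad\text{and hence}\qquad r'|\xi\in X_\delta.\tag{4.2}$$
By the short sweep, it suffices to show that $\sigma^{r'}_\xi\le\delta$ always holds. This is true for $\xi=\xi_0$, so (4.2) holds there.

If $\xi<\xi_0$, the model $N^{\xi_0}_{\sigma^{r'}_{\xi_0}}$ contains $r'|\xi_0$ and its small set of active coordinates. It therefore contains $\sigma^{r'}_\xi$, which is consequently below δ.

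Suppose $\xi>\xi_0$ and $\sigma^{r'}_\xi>\delta$. By part 1 at ξ and elementarity, there is a ξ-good $t\le r'|\xi$ in $N^\xi_{\sigma^{r'}_\xi}$ with $\sigma^t_{\xi_0}>\delta$. For each active $\eta>\xi$, the model $N^\eta_{\sigma^{r'}_\eta}$ contains $r'|\eta$, hence $h_\xi(\sigma^{r'}_\xi)$, hence $t$. So the infimum of $t$ and $r'$ is μ-good. This contradicts the definition of δ and proves (4.2).

In particular, the supremum δ is not attained. Good conditions are closed under small infima, so $\delta\in E$. By minimality of δ, the height at any active coordinate of any extension can be raised above any given ordinal below δ.

Build a continuous descending sequence of extensions $\langle r_i:i<\lambda\rangle$ such that
$$\sigma^{r_{i+1}}_\xi>\max(\delta_i,\sigma^{r_i}_\xi)\quad\text{for all }\xi\text{ active in }r_i.$$
For each ξ that ever becomes active, $A^\xi$ is unbounded below δ, and club many $i$ satisfy
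$$l^{r_i}_\xi=i,\qquad \sigma^{r_i}_\xi=\delta_i,\qquad (A^\xi\restriction[\delta_i,\delta))\cap z^{\xi,\delta}_i{\downarrow}=\emptyset.\tag{4.3}$$
The first two statements follow from continuity. The third follows from (G), (4.1) and clause 2 of Definition 3.1. The active sets are small and increase continuously. So by a diagonal intersection, club many $i$ satisfy (4.3) for every ξ active in $r_i$.

Let $\bar r_i$ be the infimum of the conditions $r_i|\xi$ for ξ active in $r_i$. By (4.2), these form a continuous descending sequence in $Y_\delta$. By (◇), choose $i$ in the above club with $\bar r_i=\rho^\delta_i$. Then $r_i|\xi=\rho^\delta_i|\xi$ for all active ξ.

The long sweep of $r_i$ to δ succeeds. Indeed, suppose it has succeeded below an active ξ. Since $l^{r_i}_\xi=i$, the condition $s_\xi$ is exactly the one used to define $z^{\xi,\delta}_i$. So it belongs to $N^\xi_\delta$, and $\delta=\sigma(b_\xi)$. By (4.3), it forces $\dot B^\xi_i$ to miss
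$$b_\xi\setminus a^{r_i}_\xi=A^\xi\restriction[\delta_i,\delta).$$
Thus (S) holds. The result of the sweep is an extension whose height at $\xi_0$ is at least δ, contradicting (4.2).

**Part 2.** Let $p\in H_\mu$, and put $r_0=r$ and $p_0=p$. Given $r_n$ and $p_n$, use part 1 and closure to find a μ-good $r_{n+1}\le r_n$ such that, for each ξ active in $r_n$, the stem of $p_n(\xi)[H_\xi]$ is contained in $a^{r_{n+1}}_\xi$. Choose $p_{n+1}\in H_\mu$ below $p_n$ and $p_{r_{n+1}}$ that forces these inclusions.

Both sequences belong to $W$. Let $r'$ and $p'$ be their infima. Then $p'\le p_{r'}$. For each ξ active in $r'$, the condition $p'\restriction\xi$ forces that $p'(\xi)$ and $p_{r'}(\xi)$ have the same stem.

By the κ-cc of $\mathbb C$, the support of $p'$ is covered by a set $d\subseteq\mu$ in $V$ of size less than κ. From a $\mathbb C$-name for $p'$, obtain in $V$ a sequence of names for the $p'(\xi)$, $\xi\in d$. Append these to the sequences $r'(\xi)$. No $*$ is added, so the result is a condition $r''\le r$.

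By induction on ξ, the condition $r''$ forces $p'\restriction\xi\in\dot K_\xi$. Indeed, at $\xi\in d$ the new entry proposes $p'(\xi)$. It is not vetoed, because either ξ is inactive or the proposal adds no nodes. Hence $r''\Vdash p\in\dot K_\mu$.

**Part 3.** Using part 2 and (Q2), build a descending sequence of consistent settled conditions $r_n\in X$, starting below $r$ and in $D$. Given $r_n$, choose $\beta_n<\kappa$ such that $r_n\in X_{\beta_n}$ and $(A^\xi\restriction\beta_n,h_\xi)\in H^\xi$ for every ξ active in $r_n$.

Since $\dot K_\mu$ is generic, the stems in each play below μ are unbounded. So we can choose $r_{n+1}$ to force that the stem of $p_{r_{n+1}}(\xi)$ has height at least $\beta_n$ for all these ξ. By (Q1), $p_{r_{n+1}}\in H_\mu$ and $\sigma^{r_{n+1}}_\xi\ge\beta_n$.

Let $r'$ be the infimum. If ξ is active in $r'$, then a tail of the conditions $r_n|\xi$ lies in $N^\xi_{\sigma^{r'}_\xi}$, and so does their infimum. The choice of $\beta_n$ also gives the first half of (G). Thus $r'$ is μ-good.

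This proves Lemma 4.2 and Theorem 4.1. ∎

## 5. Composing extensions

Descending λ-sequences in $P_\nu$ need not have lower bounds. We can nevertheless compose λ many extension procedures, provided each can be asked to avoid given branches.

For a set $y$ of nodes, let $\operatorname{pr}_\delta(y)$ be obtained by replacing each node above level δ with its predecessor at level δ.

An *operator* Θ for $P_\nu$ is a sequence of $P_\mu$-names, for $\mu<\nu$, for functions
$$(q,y)\longmapsto\Theta_\mu(q,y)\le_{y{\downarrow}}q,$$
defined for $q\in Q_\mu$ and small sets $y$ of nodes. It must have a *support* $d\subseteq\nu$ of size at most λ and a *height* $\delta<\kappa$, such that it is forced that
$$\Theta_\mu(q,y)=q\ \text{ for }\mu\notin d,\qquad \Theta_\mu(q,y)=\Theta_\mu(q,\operatorname{pr}_\delta(y))\ \text{ for all }\mu.$$

A *restraint* is a sequence $y=\langle y_\mu:\mu<\nu\rangle$ of small sets of nodes, empty outside a small set of coordinates. Applying Θ coordinatewise to $p$ and $y$ gives a condition $\Theta(p,y)\le p$. Operators restrict to shorter iterations, and extend to longer ones by the identity.

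For generic $H$, write $p[H]=\langle p(\xi)[H_\xi]\rangle_\xi$. Operators also act on these sequences, which we order coordinatewise. For a λ-model $R$ of $W$ containing $P_\mu$, put
$$R^H_\mu=\{p[H]:p\in R\cap P_\mu\}.$$
This set is closed under small descending infima. It is also closed under every operator in $R$, applied with an *arbitrary* restraint. To see this, restrict the restraint to the operator's support and project it to the operator's height. The result is coded by a small subset of $R$. It lies in $W$ by closure of the forcing, and hence lies in $R$.

**Lemma 5.1.** *Let $\langle\Theta^\tau:\tau<\theta\rangle$ be operators, where $\theta<\kappa$. There are operators $\Sigma^{\alpha\beta}$ for $\alpha\le\beta\le\theta$, with $\Sigma^{\alpha\beta}$ depending only on $\langle\Theta^\tau:\tau<\beta\rangle$, that have the following property.*

*Let $\tau<\theta$, and let $R$ be a $\lambda$-model containing $P_\mu$ and all $\Sigma^{\alpha\beta}$ with $\beta\le\tau$. For every generic $H$, every $q\in R^H_\mu$ and every restraint $y$, there are $q'\in R^H_\mu$ and a restraint $y'$ such that*
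$$\Sigma^{0\theta}(q,y)\le\Theta^\tau(q',y').$$

*Proof.* Define the operators by recursion on β, making all choices by a fixed well-order. Let $\Sigma^{\beta\beta}$ be the identity, and for $\alpha\le\beta$ put
$$\Sigma^{\alpha,\beta+1}(q,y)=\Theta^\beta(\Sigma^{\alpha\beta}(q,y),y).$$

For limit $\beta>\alpha$, take a continuous increasing cofinal sequence $\langle\beta_i:i<\operatorname{cf}\beta\rangle$ with $\beta_0=\alpha$. Let $d$ be the union of the supports of the $\Theta^\tau$ for $\tau<\beta$. At a coordinate $\xi\in d$, work in $W[H_\xi]$ and define
$$q_0=q,\qquad q_{i+1}=\Sigma_\xi^{\beta_i\beta_{i+1}}(q_i,y\cup z_i),$$
taking infima at limits. The value $\Sigma_\xi^{\alpha\beta}(q,y)$ is the union of the stems together with the supremum of the promises. We must choose the $z_i$ so that this is a lower bound.

If $\operatorname{cf}\beta<\lambda$, put $z_i=\emptyset$. Otherwise, write $d$ in $W$ as an increasing union of small sets $d_i$, $i<\lambda$. Let $S$ be the closure of $\{q\}$ under small descending infima and the functions $\Sigma_\xi^{\alpha'\beta'}(\cdot,x)$, for $\beta'<\beta$ and small $x$. Since operators have bounded height, $|S|\le\lambda$.

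Choose $\delta^*<\kappa$ above $\sigma(a)$ for all $(a,h)\in S$. Choose $\gamma^*<\kappa$ above $h(\delta)$ for all $(a,h)\in S$ and $\delta\le\delta^*$. By diagonalization, choose increasing small sets $z_i$ such that:

- $z_i=\emptyset$ while $\xi\notin d_i$;
- for each $\gamma<\gamma^*$, we have $y^\gamma_i\subseteq z_i$ for all large $i$.

All $q_i$ lie in $S$, so Lemma 3.2(b) gives the lower bound. We have defined an operator with support $d$, whose height is the supremum of the earlier heights. For fixed $i$, the sets $z_i$ at the various coordinates form a restraint, because $d_i$ is small.

Finally, prove the stated property for $\Sigma^{\alpha\beta}$ whenever $\alpha\le\tau<\beta$, by induction on β. If $\beta=\tau+1$, take $q'=\Sigma^{\alpha\tau}(q,y)$. Other successor steps are immediate. At a limit, find $i$ with $\beta_i\le\tau<\beta_{i+1}$. The sequence formed by the $q_i$ at all coordinates belongs to $R^H_\mu$, by the closure properties above. Apply the induction hypothesis to $\Sigma^{\beta_i\beta_{i+1}}$. ∎

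## 6. Proof of Theorem A

**Proposition 6.1.** *For every $\nu<\kappa^+$, the forcing $P_\nu$ is sound and has the following property.*

**(B$_\nu$)** *For every $Z\subseteq P_\nu$ of size at most $\lambda$ and every name $\dot\alpha$ for an ordinal below $\kappa$, there are an operator $\Theta$ and $\beta<\kappa$ such that $\Theta(p,y)\Vdash\dot\alpha<\beta$ for all $p\in Z$ and all restraints $y$.*

Assume the proposition holds below ν. By elementarity, the corresponding statements hold below $j(\nu)$ in $W^*$, and Section 5 applies to $j(P_\nu)$ there.

**Lemma 6.2.** *In $W$, let $M\prec\mathcal H(\chi)$ have size $\kappa$, include $\kappa$, and contain the iteration up to $\nu$. In $W^*$ there is an operator $\Theta$ for $j(P_\nu)$ with the following property.*

*Suppose $p\in M\cap P_\nu$, $y$ is a restraint, and $H^*$ is a $W^*$-generic filter containing $\Theta(j(p),y)$. Then there is a $W$-generic filter $K\subseteq P_\nu$ in $W^*$ with $j[K\cap M]\subseteq H^*$. For the empty restraint, $K$ depends only on $p$.*

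*Proof.* Note that $\nu\subseteq M$, and that $M$ has size λ in $W^*$. For $\mu<\nu$ write $\mu^*=j(\mu)$. At coordinate $\mu^*$, downward closures refer to the tree named by $j(\dot U_\mu)$. We continue to write $\vec y^{\,\gamma}$ for the terms of the image of our enumeration.

Let $h^*_\mu$ name the pointwise supremum of all $j(\dot h)$, where $\dot h\in M$ is a $P_\mu$-name for a promise. Let $\dot\alpha_\mu$ name the least ζ such that $W_\zeta$ contains:

- every set $(y{\downarrow})\restriction\kappa$, for small $y$;
- every sequence $\langle(y^\gamma_i{\downarrow})\restriction\kappa:i<\lambda\rangle$, for $\gamma<h^*_\mu(\kappa)$.

There are at most λ such objects, and they belong to $W^*$ because $j(P_\mu)$ is sound. By the chain condition of the collapse, $\dot\alpha_\mu$ is a $j(P_\mu)$-name for an ordinal below $j(\kappa)$.

*Step 1: an operator that performs the plays.* Let $\vec\zeta=\langle\zeta_\mu:\mu<\nu\rangle\in V$ be an increasing sequence of $V$-inaccessibles between κ and $j(\kappa)$. We specify it in Step 2. Put $\kappa_\mu=\zeta_\mu+2$.

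The generic surjection $g_{\kappa,\zeta_\mu+1}$ lists all nice $\mathbb C(j(\kappa))\restriction\zeta_\mu$-names for subsets of $\lambda\times\kappa\times\lambda$. It therefore yields an enumeration $\langle\vec C^{\,k}:k<\lambda\rangle$ of all λ-sequences of subsets of $\kappa\times\lambda$ in $W_{\zeta_\mu}$. Put
$$\mathcal C^\mu_i=\{C^k_l:k,l\le i\}.$$
These families have canonical $\mathbb B_\mu$-names.

Define an operator Π with support $j[\nu]$ and height κ. To compute $\Pi_{\mu^*}((a,h),y)$ in $W^*[H^*_{\mu^*}]$, proceed as follows.

Look for a $W$-generic $K_\mu\subseteq P_\mu$ whose generic set at each $\xi<\mu$ is the restriction to κ of the generic set of $H^*$ at $\xi^*$. By Lemma 3.2(c) and (3.1), there is at most one. Suppose it exists and $(a,h\restriction\kappa)\in\dot Q_\mu[K_\mu]$. Run the play at μ from this condition, using the families $\mathcal C^\mu_i$. If $y\ne\emptyset$, add $(y{\downarrow})\restriction\kappa$ to each family and treat μ as a member of $I$.

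Let $A$ be the union of the stems of this play. The value of the operator is $(A,h^*_\mu)$, provided $(A,h^*_\mu)\le_{y{\downarrow}}(a,h)$. In all other cases the value is $(a,h)$.

The restriction of Π to coordinates below $\mu^*$ depends only on $\vec\zeta\restriction\mu$.

*Step 2: choosing $\vec\zeta$.* Define operators $\Theta^\mu$ for $j(P_\mu)$ by recursion on $\mu<\nu$, and let $\Sigma^{\alpha\beta}$ be their composites from Lemma 5.1.

At stage μ, choose a λ-model $R_\mu$ of $W^*$ that includes $j[M\cap P_\mu]$. It must also contain $j(P_\mu)$, the restriction of Π below $\mu^*$, and all $\Sigma^{\alpha\beta}$ with $\beta\le\mu$. By the image of (B$_\mu$), choose $\Theta^\mu$ and $\beta_\mu<j(\kappa)$ such that
$$\Theta^\mu(p',y')\Vdash\dot\alpha_\mu<\beta_\mu\quad\text{for all }p'\in R_\mu\cap j(P_\mu)\text{ and all restraints }y'.$$

Make all choices by a fixed well-order. Then $\beta_\mu=F(\vec\zeta\restriction\mu)$ for a function $F\in W^*$ whose domain belongs to $V$. By the $j(\kappa)$-cc, $F$ is bounded pointwise by a function in $V$ with values below $j(\kappa)$. We can therefore choose $\vec\zeta$ recursively in $V$ so that $\zeta_\mu\ge\beta_\mu$ for all μ. Fix this sequence and put
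$$\Theta(q,y)=\Sigma^{0\nu}(\Pi(q,y),y).$$

*Step 3: verification.* Let $p,y,H^*$ be as in the statement, and let $\mu<\nu$. Below $\mu^*$, the sequence $\Pi(j(p),y)[H^*]$ is the value of a condition in $R_\mu$. By Lemma 5.1 and (3.1), $H^*_{\mu^*}$ contains some $\Theta^\mu(p',y')$ with $p'\in R_\mu$. Hence
$$\dot\alpha_\mu[H^*]<\zeta_\mu.\tag{6.1}$$

Put $p^0=p$ and $I=\{\mu<\nu:y_{\mu^*}\ne\emptyset\}$. For $\mu\in I$, (6.1) shows that $(y_{\mu^*}{\downarrow})\restriction\kappa$ has a $\mathbb B_\mu$-name. Add this name to each $\dot{\mathcal C}^\mu_i$. The added names form a small sequence, which belongs to $W$ because $W^*[H^*]$ is a closed extension of $W$.

Theorem 4.1, applied to these data, gives a $W$-generic $K\in W^*$ containing $p$. If $y$ is empty, the data do not depend on $H^*$.

We show by induction on $\mu\le\nu$ that $j[K_\mu\cap M]\subseteq H^*_{j(\mu)}$, and that for $\xi<\mu$ the generic set of $H^*$ at $\xi^*$ restricts to the generic set of $K$ at ξ. For $p'\in P_\nu$, the support of $j(p')$ is the pointwise image of the support of $p'$. So by (3.1) it suffices to treat one coordinate at a time.

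Assume the statement at $\mu<\nu$. By the κ⁺-cc of $P_\mu$, the set $K_\mu\cap M$ meets every dense set in $M$. Hence the tree at $\mu^*$, restricted to κ, is $\dot U_\mu[K_\mu]$. Likewise, if $\dot q\in M$ names a condition and $\dot q[K_\mu]=(a,h)$, then
$$j(\dot q)[H^*]=(a,h'),\qquad\text{where }h'\restriction\kappa=h\text{ and }h'\le h^*_\mu.$$
In particular, the play used to compute $\Pi(j(p),y)$ at $\mu^*$ is the play defining $K^\mu$. Let $A$ be its generic set, so $\sigma(A)=\kappa$.

Suppose $\dot q$ is as above and $(a,h)\in K^\mu$. We claim that $(A,h^*_\mu)\le(a,h')$. All requirements below κ hold by Lemma 3.2(c). It remains to check clause 2 at κ, which now has cofinality λ.

Let $\gamma<h^*_\mu(\kappa)$. By (6.1), the sequence of thin sets $(y^\gamma_i{\downarrow})\restriction\kappa$ is some $\vec C^{\,k}$. Suppose $i\ge k$ is beyond the first occurrence of $*$. Then the vetoes ensure that all nodes added from stage $i$ onward avoid $y^\gamma_i{\downarrow}$. For club many $i$, the height of the stem at stage $i$ equals the $i$th term of the fixed cofinal sequence in κ. This gives clause 2 and proves the claim.

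The vetoes also keep all new nodes out of $y_{\mu^*}{\downarrow}$. Applying the claim to $\dot q=p(\mu)$, we see that the value of Π is $(A,h^*_\mu)$. So this condition belongs to the filter of $H^*$ at $\mu^*$. By the claim, so does $j(\dot q)[H^*]$ whenever $\dot q\in M$ and $\dot q[K_\mu]\in K^\mu$. This completes the induction. ∎

*Proof of Proposition 6.1.* Given $p\in P_\nu$, apply Lemma 6.2 with $p\in M$. The condition $\Theta(j(p),\emptyset)$ forces $j[K\cap M]\subseteq\dot H^*$ for one fixed $K$. For each $\mu<\nu$, some member of $K_\mu\cap M$ decides the stem of $p(\mu)$. So $\Theta(j(p),\emptyset)$ decides all stems of $j(p)$. By elementarity, some extension of $p$ decides all stems of $p$.

Repeat this ω times and take the infimum. Its stems can be replaced by check names. Thus conditions with check stems are dense, and $P_\nu$ is κ⁺-cc. It follows that in Lemma 6.2, the set $K\cap M$ meets every dense subset of $P_\nu$ in $M$.

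If $\dot f\in M$ names a function from λ to the ordinals, then $\Theta(j(p),\emptyset)$ decides every value of $j(\dot f)$. By elementarity, some extension of $p$ decides $\dot f$. So $P_\nu$ is sound.

Finally, given $Z$ and $\dot\alpha$, take $M$ containing both. Then $j(Z)=j[Z]$, and $\Theta(j(p),y)\Vdash j(\dot\alpha)<\kappa$ for all $p\in Z$ and all restraints $y$. Since $\kappa<j(\kappa)$, elementarity gives (B$_\nu$). ∎

*Proof of Theorem A.* The forcing $P_{\kappa^+}$ is the union of the earlier stages. It is closed and has size κ⁺. Conditions with check stems are dense, so $\kappa^\lambda=\kappa$ and the Δ-system lemma give the κ⁺-cc. Thus every κ-sequence of ordinals in a generic extension $W[H]$ appears at an earlier stage.

By Proposition 6.1, no λ-sequences are added. So all cardinals of $W$ are preserved, and counting nice names shows that GCH holds in $W[H]$.

Suppose $U$ is a κ-Souslin tree in $W[H]$. It belongs to some $W[H_\xi]$ and is Aronszajn in every later intermediate model. By the bookkeeping, it is the tree used at some later stage. Lemma 3.2(d) then gives it an antichain of size κ, a contradiction. ∎

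## 7. Proof of Theorem B

This section is independent of the forcing. Let $E=\{\gamma<\kappa:\operatorname{cf}\gamma=\lambda\}$. For $0<\gamma<\kappa$, fix surjections
$$e_\gamma:\lambda\to\gamma,\qquad d_\gamma:\lambda\to\{C\cap\gamma:C\in\mathcal D\},$$
and put $\gamma(i)=\sup e_\gamma[i]$. Enumerate the bounded subsets of $\kappa\times\lambda$ as $\langle a_\xi:\xi<\kappa\rangle$.

**A tree for each sequence of clubs.** Given clubs $c_\gamma\subseteq\lambda$ for $\gamma\in E$, build a tree $T$ on $\kappa\times\lambda$ in which each node has extensions at all higher levels. Give every node λ immediate successors. At limit levels of small cofinality, put one node above each cofinal branch. At $\gamma\in E$, put one node above each of the following branches $b_x$, for $x\in T\restriction\gamma$.

Choose $i_x\in c_\gamma$ with $\gamma(i_x)$ above the height of $x$, and extend $x$ to that level. Continue along $c_\gamma$, taking limits at its limit points. At step $i$ we have a node of height $\gamma(i)$. Let $i^+$ be the next point of $c_\gamma$. We *treat* all pairs $(\beta,\xi)$ of elements of $e_\gamma[i^+]$ such that
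$$\beta\in E,\qquad\beta>\gamma(i),\qquad a_\xi\text{ is a maximal antichain of }T\restriction\beta.$$
Take these pairs in nondecreasing order of β. For each, extend the current node within $T\restriction\beta$ to lie at or above a member of $a_\xi$. This is possible because the set of pairs is small and $\operatorname{cf}\beta=\lambda$. Then extend to level $\gamma(i^+)$.

Suppose there are no κ-Souslin trees. Since $T$ is splitting, it has a maximal antichain $A$ of size κ. For every $\gamma\in E$, some $b_x$ therefore misses $A$. Put $\epsilon(\gamma)=i_x$. Then:

**(†)** No pair $(\beta,\xi)$ with $a_\xi\subseteq A$ is treated at γ at a step $i\ge\epsilon(\gamma)$.

**Repeating the construction ω times.** Take Skolem hulls in a large $\mathcal H(\chi)$ with a fixed well-order. Let $\pi_0=(\vec e,\vec d,\vec a)$. Given $\pi_n$, put
$$N_n(\gamma,i)=\operatorname{Hull}(i\cup\{\gamma,\pi_n\}),\qquad c^n_\gamma=\{i<\lambda:N_n(\gamma,i)\cap\lambda=i\}.$$
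These clubs give $T_n,A_n,\epsilon_n$ as above. Let $\pi_{n+1}=(\pi_n,\epsilon_n)$.

Put $c_\gamma=\bigcap_n c^n_\gamma$ and $N(\gamma,i)=\bigcup_n N_n(\gamma,i)$. For $i\in c_\gamma$, we have $N(\gamma,i)\cap\gamma=e_\gamma[i]$, and $\epsilon_n(\gamma)<i$ for all $n$.

Choose $C\in\mathcal D$ so sparse that the following holds. Whenever $\beta^-<\beta$ are successive points of $C$ and $n<\omega$, there are $\beta_n\in E\cap(\beta^-,\beta)$ and $\xi_n<\beta$ such that $a_{\xi_n}=A_n\restriction\beta_n$ is a maximal antichain of $T_n\restriction\beta_n$. All these $\beta_n$ and $\xi_n$ lie in $e_\beta[k]$ for some $k<\lambda$. Fix one $k$ that works for an unbounded set $Y$ of such β.

Take $\delta\in E$ with $Y\cap\delta$ unbounded in δ. Choose $i\in c_\delta$ with $i\ge k$ and $C\cap\delta\in d_\delta[i]$. Then fix $\beta\in Y\cap\delta$ above $\delta(i)$, together with its $\beta^-$, $\beta_n$ and $\xi_n$.

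Call a pair $(\gamma,i)$ *suitable* if $\gamma\in E$ is a limit point of $C$, and
$$k\le i\in c_\gamma,\qquad C\cap\gamma\in N(\gamma,i),\qquad \gamma(i)\le\beta<\gamma.$$
We have just found a suitable pair. Choose one with γ least, and then with $i$ largest, which is possible by continuity. By elementarity, $\gamma(i)$ is a limit point of $C$, so $\gamma(i)\le\beta^-$.

Let $m$ be the next point of $c_\gamma$ after $i$, and let $N=N(\gamma,m)$. Since $\gamma(m)>\beta$, there is a least $\gamma'\in N\cap[\beta,\gamma)$. We claim that $\gamma'=\beta$. Suppose instead that $\gamma'>\beta$.

- The ordinal $\sup(C\cap\gamma')$ belongs to $N$ and is at least β. So it equals $\gamma'$.
- The set $N\cap\gamma'$ is contained in β. As $N\cap\lambda$ is an ordinal, this gives $\operatorname{cf}\gamma'=\lambda$. It also gives $\gamma'(m)\le\beta$.
- We have $N(\gamma',m)\subseteq N$, so $m\in c_{\gamma'}$.
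- The set $C\cap\gamma'$ belongs to $N$, so it equals $d_{\gamma'}(l)$ for some $l<m$. Hence it belongs to $N(\gamma',m)$.

So $(\gamma',m)$ is suitable, contradicting the minimality of γ. This proves that $\beta\in e_\gamma[m]$.

Let $m_n$ be the next point of $c^n_\gamma$ after $i$. The clubs $c^n_\gamma$ decrease with $n$, so $m=\sup_n m_n$. Thus $\beta\in e_\gamma[m_n]$ for some $n$. Since $k\le i$,
$$\beta_n,\xi_n\in e_\beta[k]\subseteq N_n(\gamma,m_n)\cap\gamma=e_\gamma[m_n].$$
Also $\beta_n>\beta^-\ge\gamma(i)$. So the pair $(\beta_n,\xi_n)$ is treated at γ at step $i$ in the construction of $T_n$. But $a_{\xi_n}\subseteq A_n$ and $i>\epsilon_n(\gamma)$, contradicting (†). ∎
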